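\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathbb F}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PE}{\mathit{PE}}
\numberwithin{equation}{section}

\title[Simple augmentation ideals]{Finitely presented groups with simple augmentation ideal from simple groupoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{group algebras, augmentation ideal, simplicity, \'etale groupoids, Leavitt algebras, finitely presented simple groups}
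\subjclass[2020]{16S34, 20C07, 20E32, 22A22, 16S88, 19C20}

\begin{document}

\begin{abstract}
Kaplansky asked when the augmentation ideal is the only non-zero proper ideal of a group algebra. We show that over every field this happens for an infinite finitely presented group. To our knowledge, no infinite finitely generated example was known over any field.

The examples come from a transfer theorem. Let $R$ be the algebra, over a finite field of characteristic $p$, of an ample groupoid with infinite compact unit space. For $n\geq 3$, the augmentation ideal of the projective elementary group $\PE_n(R)$ over a field $K$ is simple if and only if $R$ is simple and $K$ does not have characteristic $p$.

By a non-linear version of the construction, we embed every countable group in a finitely generated group whose augmentation ideal is simple over all fields at once. For all of these groups, every non-trivial unitary representation weakly contains the regular representation.
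\end{abstract}

\maketitle

\section{Introduction}

This paper connects two old questions on the simplicity of algebras with a multiplicative basis. The solution of the first will be used to produce examples for the second.

Munn asked which inverse semigroups with zero have a simple contracted algebra~\cite{Munn}. His question was answered by Steinberg and Szak\'acs~\cite{SS} by way of the algebras of ample groupoids introduced in~\cite{Steinberg}. Extending the second countable case~\cite{CEPSS}, they showed that such an algebra is simple exactly when the groupoid is minimal and effective and there are no non-zero singular functions. They also determined how the answer can vary with the characteristic.

For a group $G$ there is no zero to contract, and the group algebra $KG$ always has the augmentation ideal $\omega(KG)$, spanned by the elements $g-1$. One says that $\omega(KG)$ is \emph{simple} if it is the only non-zero proper ideal of $KG$. The counterpart of Munn's question, raised by Kaplansky in 1965 (see~\cite{BHPS,Zalesskii}), is to determine when this happens. The group must be simple, but the condition is far stronger. It says that the elements of $G$ satisfy no linear relation in any non-trivial representation, provided that $G$ is infinite. For instance, a permutation group containing non-trivial elements $g,h$ with disjoint supports is excluded, since $(g-1)(h-1)$ annihilates the permutation module. This rules out Thompson's groups, the R\"over--Nekrashevych groups and the simple groups obtained from topological full groups.

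The first infinite examples, due to Bonvallet, Hartley, Passman and Smith~\cite{BHPS}, were algebraically closed groups and Hall's universal groups. Later work of Zalesskii, Hartley, Leinen, Puglisi and others showed that the property is common among simple locally finite groups~\cite{Zalesskii,HZ,LP}. None of these groups is finitely generated, and we know of no infinite finitely generated example in the literature. Our first theorem provides finitely presented ones.

For an algebra $R$ over a field $k$, let $E_n(R)$ be the group generated by the elementary $n\times n$ matrices, and let $\PE_n(R)$ be its quotient by $E_n(R)\cap k^\times$. The Leavitt algebra $L_k(1,2)$ has generators $x_1,x_2,y_1,y_2$ and relations $y_ix_j=\delta_{ij}$ and $x_1y_1+x_2y_2=1$.

\begin{theorema}
Let $k$ be a finite field of characteristic $p$. Then $G=\PE_5(L_k(1,2))$ is an infinite finitely presented group, and for a field $K$ the ideal $\omega(KG)$ is simple if and only if $K$ does not have characteristic $p$. In particular, over every field there is an infinite finitely presented group with simple augmentation ideal.
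\end{theorema}

These groups have Kazhdan's property~(T) by~\cite{EJ}. For $k=\F_2$, finite presentability was recently proved by Khanh~\cite{Khanh}. We give a proof for all finite fields. The assertion about ideals is a case of the following result, which turns the simplicity theorem of~\cite{SS} into a simplicity theorem for group algebras.

\begin{theoremb}
Let $\G$ be an ample groupoid with infinite compact unit space, let $k$ be a finite field of characteristic $p$, and put $G=\PE_n(k\G)$ with $n\geq 3$. For a field $K$, the ideal $\omega(KG)$ is simple if and only if:
\begin{enumerate}
\item $k\G$ is simple, that is, $\G$ is minimal and effective and $k\G$ has no non-zero singular functions;
\item $K$ does not have characteristic $p$.
\end{enumerate}
\end{theoremb}

The groupoid need not be Hausdorff or second countable. The exceptional characteristic is unavoidable for matrix groups, because of the adjoint representation. It disappears when we replace linear transformations of finite vector spaces by arbitrary permutations.

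\begin{theoremc}
Every countable group embeds in a finitely generated group $\Gamma$ such that $\omega(K\Gamma)$ is simple for every field $K$. Moreover, for every commutative ring $K$ with unit, the ideals of $K\Gamma$ are exactly the sets $\mathfrak a+\mathfrak b\,\omega(K\Gamma)$, where $\mathfrak a\subseteq\mathfrak b$ are ideals of $K$.
\end{theoremc}

We do not know whether a single finitely presented infinite group can serve for all fields.

The proofs resemble those of uniqueness theorems for groupoid algebras. Given $x\in KG$, we find idempotents $e$, coming from characters of a finite abelian subgroup, such that $exe$ is the identity coefficient of $x$ times $e$. These idempotents are contractive in every isometric representation. As a result, for the groups with simple augmentation ideal in Theorems~A--C, every non-trivial unitary representation weakly contains the regular representation, and $\ell^1(G)$ has only one non-zero proper closed ideal (Corollary~\ref{c:analytic}).

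The idea of using commuting conjugates to shorten an element of a group algebra is from~\cite{BHPS}. Their groups are rich enough to place any finite subset inside a suitable wreath product. In a finitely generated simple group we need a substitute, because the subset may generate the whole group. Ours is Lemma~\ref{l:local}: on a sufficiently small part of the unit space, finitely many given elements act like elements of a finite subgroup. This is a form of the light cone argument for circuits, expressed in terms of the multisections of Nekrashevych~\cite{Nek}. The same lemma drives the proof of finite presentability. The groups in Theorem~C are groupoid relatives of Salo's groups of gate lattices~\cite{Salo}.

Section~\ref{s:prelim} defines the groups and proves the local decomposition. Section~\ref{s:criterion} gives a criterion for simplicity of an augmentation ideal and does not involve groupoids. Theorem~B is proved in Section~\ref{s:linear}, Theorem~A in Section~\ref{s:fp} and Theorem~C in Section~\ref{s:gates}.

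\section{Ample groupoids and their groups}\label{s:prelim}

This section recalls the facts about groupoid algebras that we need and introduces two families of groups. Our commutator convention is $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Ample groupoids and their algebras}
We follow the terminology of~\cite{SS}. An \emph{ample groupoid} $\G$ is an \'etale groupoid whose unit space $X$ is Hausdorff and has a basis of compact open sets. By a \emph{bisection} we always mean a compact open local bisection. The bisections form an inverse semigroup with involution $U\mapsto U^\ast$, whose idempotents are the compact open subsets of $X$. A bisection $U$ induces a homeomorphism $w\mapsto Uw$ from its domain $d(U)$ to its range $r(U)$. The groupoid is \emph{minimal} if every orbit is dense. It is \emph{topologically free} if every non-empty open set of isotropy arrows meets $X$, and \emph{effective} if every such set lies in $X$.

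For a field $k$, the algebra $k\G$ is the span of the characteristic functions of bisections, with $\chi_U\chi_V=\chi_{UV}$. A function in $k\G$ is \emph{singular} if the set where it is non-zero has empty interior. The singular functions form an ideal, and the quotient by it is the \emph{essential algebra}.

\begin{Thm}[{\cite[Theorem~A]{SS}}]\label{t:SS}
The algebra $k\G$ is simple if and only if $\G$ is minimal and effective and $k\G$ has no non-zero singular functions.
\end{Thm}

Unless stated otherwise, \emph{$\G$ will be minimal and topologically free, with $X$ compact and infinite}. Then $X$ has no isolated points, so each orbit meets each non-empty open set in infinitely many points.

\subsection{Towers}
A \emph{tower} is a finite non-empty set $\tau$ of bisections, called its \emph{levels}, having pairwise disjoint ranges and a common non-empty domain, called its \emph{base}. The union of the ranges is denoted $\supp\tau$. If $B$ is a non-empty bisection whose range lies in the base, then $\tau B=\{UB: U\in\tau\}$ is a tower, which we call a \emph{restriction} of $\tau$. We identify the levels of $\tau B$ with those of $\tau$. In particular, $B$ may be a compact open subset of the base.

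\begin{Lem}\label{l:towers}
The following hold.
\begin{enumerate}
\item Given bisections $U_1,\ldots,U_m$, every non-empty compact open subset of $X$ contains a non-empty compact open set $W$ such that the non-empty sets $U_iW$ have domain $W$, and any two of them are equal or have disjoint ranges.
\item Let $\tau_1,\ldots,\tau_m$ be towers, repetitions allowed, and let $w$ lie in the base of $\tau_1$. There are restrictions $\tau_iB_i$ with pairwise disjoint supports and a common base, where $B_1$ is a compact open neighborhood of $w$.
\item Let $\sigma,\tau$ be towers. The base of $\sigma$ has a finite partition into compact open sets $Z$, for each of which there is a restriction $\tau B$ such that $\sigma Z\sqcup\tau B$ is a tower.
\end{enumerate}
\end{Lem}
\begin{proof}
The requirements in (1) survive shrinking $W$, so we can arrange them one at a time. First shrink $W$ so that it lies in $d(U_i)$ or misses it, for each $i$. Now suppose that $W\subseteq d(U_i)\cap d(U_j)$. If $U_iw\neq U_jw$ for some $w\in W$, a small neighborhood of $w$ gives disjoint ranges. Otherwise $U_j^\ast U_iW$ is a non-empty open set of isotropy arrows. It therefore contains a non-empty compact open $W'\subseteq X$, and $U_iW'=U_jW'$.

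For (2), put $w_1=w$ and choose successively points $w_i$ in the base of $\tau_i$ and in the orbit of $w$, so that the finite sets $\{Uw_i: U\in\tau_i\}$ are pairwise disjoint. Only finitely many points are forbidden at each step. Take bisections $B_i$ with $B_iw=w_i$, where $B_1\subseteq X$, and restrict them to a small neighborhood of $w$. Statement (3) follows from (2) by compactness.
\end{proof}

A \emph{local system} on a group $G$ is a family of subgroups $G_\tau$, indexed by the towers, such that:
\begin{enumerate}
\item[(L1)] the $G_\tau$ generate $G$;
\item[(L2)] $G_\tau\leq G_\rho$ if $\tau\subseteq\rho$, and $G_{\tau B}=G_\tau$ if $r(B)$ is the whole base of $\tau$;
\item[(L3)] $G_\tau\subseteq G_{\tau W_1}G_{\tau W_2}$ if the base of $\tau$ is the disjoint union of non-empty compact open sets $W_1,W_2$;
\item[(L4)] $G_\tau$ and $G_\rho$ commute if $\tau$ and $\rho$ have disjoint supports.
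\end{enumerate}
Let $G_\tau^\perp$ be the subgroup generated by the $G_\rho$ with $\supp\rho\cap\supp\tau=\emptyset$. It commutes with $G_\tau$.

\begin{Lem}[Local decomposition]\label{l:local}
Let $G$ have a local system, let $F\subseteq G$ be finite and let $\tau$ be a tower. There are a non-empty compact open subset $W$ of the base of $\tau$ and a tower $\rho\supseteq\tau W$ such that
\[F\subseteq G_\rho\, G_{\tau W}^\perp.\]
Any such inclusion remains true when $W,\rho$ are replaced by $W',\rho W'$, where $W'\subseteq W$ is non-empty and compact open.
\end{Lem}
\begin{proof}
The last statement follows from (L3), because $G_{\rho(W\setminus W')}$ and $G^\perp_{\tau W}$ lie in $G^\perp_{\tau W'}$. By successive shrinking and Lemma~\ref{l:towers}(1), it now suffices to treat $F=\{g\}$.

Suppose first that $g\in G_\sigma$. Apply Lemma~\ref{l:towers}(1), inside the base of $\tau$, to the bisections $U$ and $V'V^\ast U$ with $U\in\tau$ and $V,V'\in\sigma$. Their non-empty restrictions to the resulting set $W$ form a tower $\rho\supseteq\tau W$. Consider the non-empty bisections of the form $B=V^\ast UW$. For each of them $\sigma B\subseteq\rho$, and so $G_{\sigma r(B)}\leq G_\rho$ by (L2). Any two of the sets $r(B)$ are equal or disjoint, since their images under a fixed $V'$ are ranges of levels of $\rho$. Let $Z$ be the complement of their union in the base of $\sigma$. If $Z\neq\emptyset$, then $\supp(\sigma Z)$ misses $\supp(\tau W)$. Thus (L3) and (L4) give $g\in G_\rho G^\perp_{\tau W}$.

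In general, induct on the length of $g$ as a product of elements of the subgroups $G_\sigma$. Write $g=sg'$ with $s\in G_\sigma$ and $g'\in G_\rho G^\perp_{\tau W}$. The first case, applied to $s$ and $\rho$, gives $W'\subseteq W$ and $\rho'\supseteq\rho W'$ with $s\in G_{\rho'}G^\perp_{\rho W'}$. Then
\[g\in G_{\rho'}G^\perp_{\rho W'}G_{\rho W'}G^\perp_{\tau W'}=G_{\rho'}G_{\rho W'}G^\perp_{\rho W'}G^\perp_{\tau W'}\subseteq G_{\rho'}G^\perp_{\tau W'}.\qedhere\]
\end{proof}

\subsection{Elementary groups and gate groups}
Let $k$ be a finite field and let $R$ be the essential algebra of $\G$ over $k$. We write $U$ for the image of $\chi_U$ in $R$. It is non-zero when $U\neq\emptyset$. The \emph{elementary group} $E(R)$ is the subgroup of $R^\times$ generated by the elements $1+a$ with $a\in PRQ$, where $P,Q\subseteq X$ are disjoint compact open sets. Put $\PE(R)=E(R)/(E(R)\cap k^\times)$.

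For a tower $\tau$, the elements $UV^\ast$ with $U,V\in\tau$ are matrix units. They span a copy of the matrix algebra $M_\tau(k)$ with identity $\supp\tau$. Let $E(R)_\tau$ be the image of $\SL_\tau(k)$ under $A\mapsto A+1-\supp\tau$. These subgroups form a local system. Indeed, (L2)--(L4) are immediate. For (L1), note that $PRQ$ is spanned by bisections $U$ with $d(U)\subseteq Q$ and $r(U)\subseteq P$, and that $1+\lambda U$ lies in the group of the tower $\{U,d(U)\}$.

Let $\G_n$ be the product of $\G$ with the pair groupoid on $\{1,\ldots,n\}$. It satisfies our standing assumptions, and its essential algebra is $M_n(R)$. For $n\geq 2$ we have
\begin{equation}\label{eq:En}
E(M_n(R))=E_n(R).
\end{equation}
To see this, it suffices to express $1+ae_{ii}$ in elementary matrices when $a\in PRQ$ and $P\cap Q=\emptyset$. For $j\neq i$ it equals $[1+ae_{ij},1+Qe_{ji}]$.

The second family consists of permutation groups of the set $C(X,\F_2)$ of locally constant functions. For such a function $f$, a tower $\tau$ and a point $w$ in its base, define $f|_{\tau w}\in\F_2^\tau$ by $U\mapsto f(Uw)$. A permutation $\nu$ of the finite set $\F_2^\tau$ determines the \emph{gate} $\nu_\tau$, given by
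\[(\nu_\tau f)|_{\tau w}=\nu(f|_{\tau w})\quad\text{for all $w$ in the base},\qquad \nu_\tau f=f\quad\text{outside }\supp\tau.\]
The gates on $\tau$ form a group $\Gamma(\G)_\tau\cong\Sym(\F_2^\tau)$. These groups form a local system on the group $\Gamma(\G)$ that they generate, which we call the \emph{gate group}.

In both cases, distinct levels $U,V$ of a tower determine a \emph{transvection} $t(U,V)$. In $E(R)$ it is $1+UV^\ast$. In $\Gamma(\G)$ it is the gate adding coordinate $V$ to coordinate $U$.

\begin{Lem}\label{l:normal}
Let $G$ be $E(R)$ or $\Gamma(\G)$, and let $|\tau|\geq 3$. Every non-central element of $G_\tau$ has normal closure $G$.
\end{Lem}
\begin{proof}
For $|\rho|\geq3$, the group $G_\rho$ is $\SL_{|\rho|}(k)$ or a symmetric group of degree at least $8$. Hence a normal subgroup of $G_\rho$ with a non-central element contains the commutator subgroup $G_\rho'$. Also $G_\sigma\leq G_\rho'$ for $\sigma\subsetneq\rho$. In the case of gates, this is because a permutation which ignores one coordinate is even.

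Let $M$ be the normal closure in question. It contains $G_\tau'$, and so it contains the transvections of $\tau$. If $U_1,U_2,U_3\in\tau$ are distinct and $W$ is a non-empty compact open subset of the base, then
\[t(U_1W,U_3W)=[t(U_1,U_2),t(U_2W,U_3W)]\in M.\]
Thus $M$ contains a transvection of each restriction of $\tau$. Now let $\sigma$ be any tower, and take $\rho=\sigma Z\sqcup\tau B$ as in Lemma~\ref{l:towers}(3). Then $G_{\sigma Z}\leq G_\rho'\leq M$. By (L3) we get $G_\sigma\leq M$, whence $M=G$.
\end{proof}

\section{A simplicity criterion for augmentation ideals}\label{s:criterion}

In this section $G$ is any non-trivial group and $p$ is a prime. By a \emph{character} of a finite elementary abelian $p$-subgroup $N\leq G$ we mean a homomorphism $\theta\colon N\to\F_p$. We say that $\theta$ \emph{excludes} $g\in G$ if there is $h\in N$ such that
\[ghg^{-1}\in N\quad\text{and}\quad\theta(ghg^{-1})\neq\theta(h).\]
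Call $G$ \emph{$p$-separated} if, for each finite non-empty $F\subseteq G\setminus\{1\}$, there are a finite elementary abelian $p$-subgroup $N$ and an element $n\in N$ such that:
\begin{enumerate}
\item $n$ has normal closure $G$;
\item every character $\theta$ of $N$ with $\theta(n)\neq0$ is conjugate, under the normalizer of $N$, to a character excluding all elements of $F$.
\end{enumerate}
We write $x(g)$ for the coefficient of $g$ in $x\in KG$, and $(x)$ for the ideal generated by $x$.

\begin{Thm}\label{t:criterion}
Let $G$ be $p$-separated and let $K$ be a commutative ring in which $p$ is invertible. Then $x(g)\,\omega(KG)\subseteq(x)$ for all $x\in KG$ and $g\in G$. In particular, $\omega(KG)$ is simple if $K$ is a field.
\end{Thm}
\begin{proof}
After translating $x$ we may take $g=1$. The ring $K'=K[\zeta]/(1+\zeta+\cdots+\zeta^{p-1})$ is a free $K$-module with a basis containing $1$. So there is a $KG$-bimodule retraction $K'G\to KG$, and it suffices to work over $K'$. In this ring, $\zeta^i-\zeta^j$ is a unit whenever $i\not\equiv j\pmod p$, because $\prod_{i=1}^{p-1}(1-\zeta^i)=p$.

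Choose $N$ and $n$ for a set $F$ containing the non-identity elements of the support of $x$. The idempotents
\[e_\theta=\frac1{|N|}\sum_{h\in N}\zeta^{-\theta(h)}h\]
sum to $1$ and satisfy $he_\theta=e_\theta h=\zeta^{\theta(h)}e_\theta$. If $\theta$ excludes an element $f\in G$, with witness $h$, then
\[\zeta^{\theta(h)}e_\theta fe_\theta=e_\theta fhe_\theta=e_\theta(fhf^{-1})fe_\theta=\zeta^{\theta(fhf^{-1})}e_\theta fe_\theta,\]
and so $e_\theta fe_\theta=0$. Consequently, if $\theta$ excludes all of $F$, then
\begin{equation}\label{eq:compress}
e_\theta xe_\theta=x(1)e_\theta.
\end{equation}
Conjugate characters have conjugate idempotents. Hence $x(1)e_\theta\in(x)$ whenever $\theta(n)\neq0$. Since
\begin{equation}\label{eq:n}
n-1=(n-1)\sum_{\theta(n)\neq0}e_\theta,
\end{equation}
we obtain $x(1)(n-1)\in(x)$. The elements $f\in G$ with $x(1)(f-1)\in(x)$ form a normal subgroup. It contains $n$, so it is $G$.
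\end{proof}

\begin{Cor}\label{c:analytic}
Let $G$ be $p$-separated for some prime $p$.
\begin{enumerate}
\item If $\pi$ is a non-trivial isometric representation of $G$ on a complex Banach space, then $|x(1)|\leq\|\pi(x)\|$ for all $x\in\mathbb CG$.
\item Every non-trivial unitary representation of $G$ weakly contains the regular representation.
\item The functions with sum zero form the only non-zero proper closed ideal of $\ell^1(G)$.
\end{enumerate}
\end{Cor}
\begin{proof}
Keep the notation of the previous proof, with $\zeta=e^{2\pi i/p}$. In (1), we have $\pi(n)\neq1$ because $n$ normally generates $G$. By \eqref{eq:n} and conjugation, there is a character $\theta$ excluding $F$ with $\pi(e_\theta)\neq0$. This idempotent has norm $1$, so \eqref{eq:compress} gives the inequality. If $\pi$ is unitary, it follows that $x\mapsto x(1)$ extends to a state on the $C^*$-algebra generated by $\pi(G)$. The associated GNS representation is the regular one, proving (2).

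For (3), a non-zero closed ideal $I$ contains an element $y$ with $y(1)=1$. Choose $x\in\mathbb CG$ with $x(1)=1$ and $\|x-y\|_1<1$. If \eqref{eq:compress} holds for $\theta$, then $\|e_\theta ye_\theta-e_\theta\|_1<1$. Thus $e_\theta ye_\theta$ is invertible in $e_\theta\ell^1(G)e_\theta$, and $e_\theta\in I$. As before, $I$ contains $\omega(\mathbb CG)$, whose closure has codimension one.
\end{proof}

\section{Simplicity for elementary groups of groupoid algebras}\label{s:linear}

The characters that we use in this section are indexed by matrices, and two of them are conjugate when the matrices have equal rank. We therefore begin with a lemma that allows us to prescribe the rank. Let $\tr_2=\mathrm{id}\otimes\tr\colon M_m(k)\otimes M_m(k)\to M_m(k)$ be the partial trace.

\begin{Lem}\label{l:rank}
Let $m\geq2$ and $0\neq\Phi\in M_m(k)$. Then $\tr_2^{-1}(\Phi)$ contains matrices of every rank from $1$ to $m^2$.
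\end{Lem}
\begin{proof}
Let $\varepsilon_1,\ldots,\varepsilon_m$ be the standard column vectors. The matrix
\[\Big(\sum_i\Phi\varepsilon_i\otimes\varepsilon_i\Big)\Big(\sum_j\varepsilon_j\otimes\varepsilon_j\Big)^{T}\]
has rank one and partial trace $\Phi$. If $C$ is the permutation matrix of the cycle $(1\,2\cdots m)$, then $\Phi\otimes e_{11}+1\otimes C$ also has partial trace $\Phi$. It sends $(v_1,\ldots,v_m)$ to $(\Phi v_1+v_m,v_1,\ldots,v_{m-1})$, and so it is invertible.

The kernel of $\tr_2$ is spanned by rank one matrices, namely the $e_{ab}\otimes e_{ij}$ and the $e_{ab}\otimes(\varepsilon_i+\varepsilon_j)(\varepsilon_i-\varepsilon_j)^T$ with $i\neq j$. Thus we can pass between the two matrices above, inside $\tr_2^{-1}(\Phi)$, in steps that change the rank by at most one.
\end{proof}

\begin{Thm}\label{t:linear}
Let $R$ be the essential algebra of $\G$ over a finite field $k$ of characteristic $p$. Then $\PE(R)$ is $p$-separated.
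\end{Thm}
\begin{proof}
Let $F$ be a finite non-empty set of non-scalar elements of $E(R)$. We first find a tower on which they remain non-scalar.

Suppose that $0\neq a\in R$. A function representing $a$ is non-singular, so it is nowhere zero on some non-empty bisection $U$. Then $aW\neq0$ for every non-empty compact open $W\subseteq d(U)$. Apply this to each $g-\lambda$, with $g\in F$ and $\lambda\in k$, and call the resulting domain $W_{g,\lambda}$. By Lemma~\ref{l:towers}(2) there is a tower $\tau$ with distinct levels $U_{g,\lambda}$ such that $r(U_{g,\lambda})\subseteq W_{g,\lambda}$. After restricting $\tau$, Lemma~\ref{l:local} provides a tower $\rho\supseteq\tau$, with base $W$ say, and decompositions
\[g=u_gv_g,\qquad u_g\in E(R)_\rho,\quad v_g\in E(R)^\perp_\tau\qquad(g\in F).\]
Let $A_g\in\SL_\rho(k)$ be the matrix of $u_g$. For $U\in\tau$ we have $v_gU=U$ and $U^\ast v_g=U^\ast$. Therefore $(u_g-\lambda)U_{g,\lambda}=(g-\lambda)U_{g,\lambda}\neq0$, and $A_g$ does not act as a scalar on the subspace $k^\tau$ of $k^\rho$. Choose $v\in k^\tau$ with $A_gv\notin kv$, and a matrix $T_g\in M_\tau(k)\subseteq M_\rho(k)$ with column space $kv$. Then
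\[D_g:=A_gT_gA_g^{-1}-T_g\neq0.\]

Next we subdivide $W$. Put $m=|\rho||F|\geq2$ and
\[I=\big(F\times\{1,\ldots,m\}\times\{1,2\}\big)\sqcup\{\infty\}.\]
By Lemma~\ref{l:towers}(2) there is a tower $\beta$ with support in $W$ whose levels are indexed by $I$. Then $\rho\beta=\{UB:U\in\rho,\ B\in\beta\}$ is a tower, and it gives a copy of $M_\rho(k)\otimes M_I(k)$ in $R$. For $T\in M_\tau(k)$ and $C\in M_I(k)$, the element $v_g$ commutes with $T\otimes C$, and so
\begin{equation}\label{eq:conj}
g(T\otimes C)g^{-1}=A_gTA_g^{-1}\otimes C.
\end{equation}

Let $\mathbf M=M_\rho(k)\otimes M_F(k)\otimes M_m(k)\cong M_m(k)\otimes M_m(k)$, and put
\[N=\{1+Y\otimes e_{12}:Y\in\mathbf M\}\leq E(R)_{\rho\beta}.\]
This is a copy of the additive group of $\mathbf M$, and it embeds in $\PE(R)$. Let $n$ be any non-identity element of $N$. It normally generates $\PE(R)$ by Lemma~\ref{l:normal}. The characters of $N$ are the maps
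\[\theta_\Theta(1+Y\otimes e_{12})=\mathrm{Tr}_{k/\F_p}\tr(\Theta Y),\qquad\Theta\in\mathbf M.\]
For invertible $P,Q\in\mathbf M$, the map $Y\mapsto PYQ^{-1}$ is induced by conjugation by a block diagonal element of $E(R)_{\rho\beta}$. Here we use the block indexed by $\infty$ to make the determinant $1$. Hence matrices $\Theta$ of equal rank give conjugate characters.

The elements $D_g\otimes e_{gg}$ of $M_\rho(k)\otimes M_F(k)$ are linearly independent. So there is $\Phi\neq0$ in this algebra with $\mathrm{Tr}_{k/\F_p}\tr(\Phi(D_g\otimes e_{gg}))=1$ for all $g\in F$. By Lemma~\ref{l:rank}, every non-zero character is conjugate to some $\theta_\Theta$ with $\tr_2\Theta=\Phi$. Put
\[h_g=1+T_g\otimes e_{gg}\otimes1\otimes e_{12}\in N.\]
By \eqref{eq:conj} we have $gh_gg^{-1}\in N$ and $\theta_\Theta(gh_gg^{-1})-\theta_\Theta(h_g)=1$. Thus $\theta_\Theta$ excludes the image of every $g\in F$.
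\end{proof}

\begin{proof}[Proof of Theorem B]
Here we do not assume that $\G$ is minimal or topologically free. Put $R=k\G$. If $R$ is simple, then Theorem~\ref{t:SS} shows that $\G$ satisfies our standing assumptions and that $R$ is its essential algebra. By \eqref{eq:En} and Theorem~\ref{t:linear}, applied to $\G_n$, the group $G$ is $p$-separated. So (1) and (2) are sufficient by Theorem~\ref{t:criterion}.

Suppose that $J$ is a non-zero proper ideal of $R$. The kernel of $G\to\PE_n(R/J)$ contains the classes of $1+ae_{12}$ for $a\in J$, but not that of $1+e_{12}$. Thus $G$ is not simple, and neither is $\omega(KG)$.

Finally, let $K$ have characteristic $p$. The group $G$ acts non-trivially by conjugation on $K\otimes_{\F_p}M_n(R)$. Since $R$ is infinite, we can choose $a_1,a_2,a_3\in Re_{12}$ that are linearly independent over $\F_p$. Let $h_i$ be the class of $1+a_i$. Then $(h_1-1)(h_2-1)(h_3-1)$ is a non-zero element of $KG$. It acts as zero, because $h_i-1$ acts by $y\mapsto a_iy-ya_i-a_iya_i$ and all products $a_ia_j$ vanish. So the annihilator of this module is a non-zero ideal that does not contain $\omega(KG)$.
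\end{proof}

\section{Finite presentation}\label{s:fp}

Fix a finite field $k$. In this section $\G$ is the groupoid of germs of the prefix replacement maps of $X=\{0,1\}^{\mathbb N}$, that is, the tight groupoid of the polycyclic monoid on two letters. It is Hausdorff, minimal and effective, and $R=k\G$ is the simple algebra $L_k(1,2)$. Every non-empty compact open subset of $X$ is the range of a bisection with domain $X$, since $X$ can be partitioned into any positive number of cylinders.

\subsection{Steinberg groups}
Let $\mathcal P$ be a partition of $X$ into at least five non-empty compact open sets. The group $\St(\mathcal P)$ has generators $x_{PQ}(a)$, for distinct $P,Q\in\mathcal P$ and $a\in PRQ$, and relations
\begin{align*}
x_{PQ}(a)x_{PQ}(b)&=x_{PQ}(a+b),\\
[x_{PQ}(a),x_{P'Q'}(b)]&=1&&\text{if }Q\neq P'\text{ and }P\neq Q',\\
[x_{PQ}(a),x_{QQ'}(b)]&=x_{PQ'}(ab)&&\text{if }P\neq Q'.
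\end{align*}
There is a homomorphism $\pi\colon\St(\mathcal P)\to E(R)$ with $x_{PQ}(a)\mapsto1+a$. Since $R$ is simple, $PRQ'$ is spanned by $PRQ\cdot QRQ'$. In particular, $\St(\mathcal P)$ is perfect. If the parts of $\mathcal P$ are the ranges of bisections $S_1,\ldots,S_n$ with domain $X$, then the maps $a\mapsto S_iaS_j^\ast$ identify $\St(\mathcal P)$ with the usual Steinberg group $\St_n(R)$, and its image with $E_n(R)$.

We use three known results.
\begin{enumerate}
\item[(K1)] The group $\St_n(A)$ is finitely presented if $A$ is a finitely presented ring and $n\geq4$~\cite{KM}.
\item[(K2)] For a finite field $k$ and $n\geq3$, the map $\St_n(k)\to\SL_n(k)$ is an isomorphism~\cite[\S9]{Milnor}.
\item[(K3)] $K_2(L_k(1,2))=0$~\cite{ABC}. That is, each element of the kernel of $\St_n(R)\to E_n(R)$ becomes trivial in $\St_N(R)$ for some $N\geq n$.
\end{enumerate}
Our task is to remove the stabilization from (K3).

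We shall also use the following standard observation, which is checked on generators. Let $P$ be a union of parts of $\mathcal P$ and let $Q$ be a part disjoint from $P$. For $a\in PRQ$ or $a\in QRP$, let $x(a)$ be the product of the commuting generators given by the components of $a$. If $g$ is a product of generators whose indices both lie in $P$, then
\begin{equation}\label{eq:action}
g\,x(a)\,g^{-1}=x\big(\pi(g)a\pi(g)^{-1}\big).
\end{equation}

The next lemma is a case of Voronetsky's root elimination~\cite{Vor}. We include a proof.

\begin{Lem}\label{l:refine}
If $\mathcal P'$ refines $\mathcal P$, then $x_{PQ}(a)\mapsto\prod x_{P'Q'}(P'aQ')$, with the product over the parts $P'\subseteq P$ and $Q'\subseteq Q$, defines an isomorphism $\St(\mathcal P)\to\St(\mathcal P')$.
\end{Lem}
\begin{proof}
Expanding commutators of products shows that the relations are preserved. To construct an inverse, we may assume that $\mathcal P=\{P_0,\ldots,P_m\}$ and that $\mathcal P'$ is obtained by splitting $P_0=Q\sqcup Q'$. Write $x_{ij}$ for $x_{P_iP_j}$. For $i\geq1$, $b\in QRP_i$ and $c\in P_iRQ'$, put
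\[\langle b,c\rangle_i=[x_{0i}(b),x_{i0}(c)]\in\St(\mathcal P).\]
As $cb=0$, its image under $\pi$ is $1+bc$. We claim that, for all $j\neq l$,
\begin{equation}\label{eq:bracket}
\langle b,c\rangle_i\,x_{jl}(a)\,\langle b,c\rangle_i^{-1}=x_{jl}\big((1+bc)a(1-bc)\big).
\end{equation}
If $\{j,l\}\neq\{0,i\}$, this follows from \eqref{eq:action} and the second relation. The remaining generators are products of commutators of generators already covered, and the claim follows for them too.

By \eqref{eq:bracket}, the brackets commute with $x_{0j}(b')$ for $b'\in QRP_j$ and with $x_{j0}(c')$ for $c'\in P_jRQ'$. Hence they commute with each other and are additive in each variable. Next let $i,j\geq1$ be distinct, and let $b\in QRP_j$, $d\in P_jRP_i$ and $c\in P_iRQ'$. Conjugate the relation $[x_{ji}(d),x_{i0}(c)]=x_{j0}(dc)$ by $x_{0j}(b)$, which commutes with $x_{i0}(c)$. This gives
\[[x_{0i}(bd)x_{ji}(d),x_{i0}(c)]=\langle b,dc\rangle_j\,x_{j0}(dc).\]
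The left side is $x_{j0}(dc)\langle bd,c\rangle_i$, because $x_{0i}(bd)$ commutes with $x_{j0}(dc)$. Therefore
\begin{equation}\label{eq:balanced}
\langle bd,c\rangle_i=\langle b,dc\rangle_j.
\end{equation}

Write $Q'=\sum_ts_ts_t'$ with $s_t\in Q'RP_1$ and $s'_t\in P_1RQ'$. For $a\in QRQ'$, define $y(a)=\prod_t\langle as_t,s_t'\rangle_1$, which is additive in $a$. By \eqref{eq:balanced}, we have $y(bc)=\langle b,c\rangle_i$ when $i\neq1$. The same holds for $i=1$, as one sees by writing $b$ as a sum of products through $P_2$. Define $y'(a)$ for $a\in Q'RQ$ symmetrically.

Send $x_{QQ'}(a)$ to $y(a)$ and $x_{Q'Q}(a)$ to $y'(a)$. Send every other generator of $\St(\mathcal P')$ to the generator of $\St(\mathcal P)$ with the same argument. A commutator relation having $x_{QQ'}$ or $x_{Q'Q}$ on its left side is preserved, by \eqref{eq:bracket} and additivity. One having such a generator on its right side is preserved because $y(bc)=\langle b,c\rangle_i$, and likewise for $y'$. The others follow directly from the relations of $\St(\mathcal P)$. We obtain a homomorphism, and checking on generators shows that it is the required inverse.
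\end{proof}

We henceforth identify all the groups $\St(\mathcal P)$ with a single group $\St$. For disjoint compact open sets $P,Q$ and $a\in PRQ$, there is then a well-defined element $x(a)\in\St$, additive in $a$. The map $\pi\colon\St\to E(R)$ is onto. Let $\St_\tau$ be generated by the $x(\lambda UV^\ast)$ with $\lambda\in k$ and $U\neq V$ in $\tau$. These subgroups form a local system. By (K2), $\pi$ is injective on $\St_\tau$ when $|\tau|\geq3$.

\subsection{Vanishing of the kernel}

\begin{Thm}\label{t:fp}
The map $\pi\colon\St\to E(R)$ is an isomorphism. Hence $E_5(R)\cong\St_5(R)$ is finitely presented.
\end{Thm}
\begin{proof}
Put $Z=\ker\pi$. Call a bisection $S$ \emph{proper} if $d(S)=X$ and $r(S)\neq X$. It defines an endomorphism $\varphi_S$ of $\St$ by $x(a)\mapsto x(SaS^\ast)$. We have
\[\pi(\varphi_S(g))=S\pi(g)S^\ast+1-SS^\ast,\]
and so $\varphi_S^{-1}(Z)=Z$.

We first show that each $z\in Z$ lies in $\varphi_S(Z)$ for some proper $S$. Apply Lemma~\ref{l:local} to the tower $\{X\}$. We get a tower $\rho$ whose base $W$ is one of its levels, and a factorization $z=uv$ with $u\in\St_\rho$ and $v\in\St^\perp_{\{W\}}$. By Lemma~\ref{l:towers}(2) we may assume that $|\rho|\geq4$. Since $\pi(u)=\pi(v)^{-1}$, we have $\pi(u)W=W=W\pi(u)$. Thus the matrix of $\pi(u)$ lies in $\SL_{\rho\setminus\{W\}}(k)$. As $\pi$ is injective on $\St_\rho$, it follows that $u\in\St_{\rho\setminus\{W\}}$. Therefore $z\in\St^\perp_{\{W\}}$. This subgroup lies in the image of $\varphi_S$ for any proper $S$ with range $P=X\setminus W$, as required.

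The same description shows that $z$ is central. Indeed, take a sufficiently fine partition having $W$ as a part. By \eqref{eq:action}, $z$ commutes with all $x(a)$ for $a\in PRW$ or $a\in WRP$, and these elements generate $\St$.

Next we show that $\varphi_S|_Z$ does not depend on the proper bisection $S$. Suppose that $S$ and $T$ have disjoint ranges. Choose $g\in\St$ with
\[\pi(g)=1-SS^\ast-TT^\ast+TS^\ast-ST^\ast\in E(R)_{\{S,T\}}.\]
The homomorphisms $h\mapsto g\varphi_S(h)g^{-1}$ and $\varphi_T$ agree after composition with $\pi$. So they differ by a homomorphism from the perfect group $\St$ to the central subgroup $Z$, and hence they coincide. In particular, $\varphi_S$ and $\varphi_T$ agree on $Z$. Any two proper bisections $S,S'$ are joined by a chain $S,T,T',S'$ of proper bisections in which consecutive terms have disjoint ranges. Thus all the $\varphi_S$ restrict to the same map $\varphi\colon Z\to Z$.

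Since $\varphi_S\varphi_S=\varphi_{SS}$, the map $\varphi$ is idempotent. We have shown that it is surjective, and so it is the identity.

Finally, identify $\St$ with $\St_5(R)$ by means of a tower $\{S_1,\ldots,S_5\}$ whose base and support are $X$. Let $z\in Z$. By (K3), $z$ becomes trivial in $\St_N(R)$ for some $N$. For a proper $S$, the tower $\{SS_1,\ldots,SS_5\}$ extends to a tower with $N$ levels and base $X$. Hence $\varphi_S$ factors through the stabilization map $\St_5(R)\to\St_N(R)$, and $z=\varphi_S(z)=1$. Finite presentability follows from (K1), because $R$ is a finitely presented ring.
\end{proof}

\begin{proof}[Proof of Theorem A]
The group $\PE_5(R)$ is the quotient of $E_5(R)$ by a finite subgroup, so it is finitely presented by Theorem~\ref{t:fp}. It contains the additive group of $R$, so it is infinite. The remaining assertion is Theorem~B.
\end{proof}

\section{Examples that are simple in every characteristic}\label{s:gates}

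We return to a general groupoid $\G$ satisfying the standing assumptions of Section~\ref{s:prelim}. In a gate group, the conjugates of a suitable element by finitely many given elements are disjoint permutations of a finite set. This works equally well for every prime.

\subsection{Ideals}

\begin{Thm}\label{t:gates}
The gate group $\Gamma=\Gamma(\G)$ is $p$-separated for every prime $p$.
\end{Thm}
\begin{proof}
We first claim that, for each $1\neq d\in\Gamma$, there are a tower $\tau_d$ and a vector $s_d\in\F_2^{\tau_d}$ such that
\begin{equation}\label{eq:moves}
f|_{\tau_dw}=s_d\quad\Longrightarrow\quad(df)|_{\tau_dw}\neq s_d
\end{equation}
for all $f\in C(X,\F_2)$ and all $w$ in the base. Choose $f_0$ and a non-empty compact open set $W$ such that $df_0$ and $f_0$ differ at every point of $W$. After shrinking $W$, Lemma~\ref{l:local} gives a tower $\tau_d$ having $W$ as a level, and a factorization $d^{-1}=\nu_{\tau_d}v$ with $v\in\Gamma^\perp_{\{W\}}$. The element $v$ does not change values on $W$. So, for $w\in W$, the value $(df)(w)$ is the $W$-coordinate of $\nu^{-1}(f|_{\tau_dw})$. The claim follows on taking $s_d=f_0|_{\tau_dw_0}$ for any $w_0\in W$. Note that \eqref{eq:moves} passes to restrictions of $\tau_d$.

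Now let $F\subseteq\Gamma\setminus\{1\}$ have $m\geq1$ elements. Let $D$ be the set of all $g'^{-1}g$ with $g\neq g'$ in $F\cup\{1\}$. By Lemma~\ref{l:towers}(2), after restricting the $\tau_d$ there is a tower $\tau$ which is the disjoint union of the $\tau_d$, for $d\in D$, and $j$ further levels, where $2^j\geq2mp$. After restricting again, Lemma~\ref{l:local} gives a tower $\rho\supseteq\tau$ with
\[g=(\nu_g)_\rho\,v_g,\qquad\nu_g\in\Sym(\F_2^\rho),\quad v_g\in\Gamma^\perp_\tau\qquad(g\in F\cup\{1\}),\]
where we take $\nu_1=1$ and $v_1=1$. For every $f$ and every $w$ in the base,
\begin{equation}\label{eq:read}
(g^{-1}f)|_{\tau w}\ \text{is the restriction to $\tau$ of}\ \nu_g^{-1}(f|_{\rho w}).
\end{equation}

There are $2^j\geq p$ vectors in $\F_2^\tau$ which restrict to $s_d$ for every $d\in D$. Choose a $p$-cycle on these vectors, and let $\alpha\in\Sym(\F_2^\rho)$ apply it to the coordinates in $\tau$. Then $\alpha_\rho\in\Gamma_\tau$, and so
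\[g\alpha_\rho g^{-1}=(\nu_g\alpha\nu_g^{-1})_\rho.\]
The $m+1$ permutations $\nu_g\alpha\nu_g^{-1}$ have pairwise disjoint supports. Indeed, suppose that a vector $t$ is moved by those belonging to $g\neq g'$, and put $d=g'^{-1}g$. Choose $f$ and $w$ with $f|_{\rho w}=t$. By \eqref{eq:read}, both $g^{-1}f$ and $g'^{-1}f=d(g^{-1}f)$ restrict to $s_d$ on $\tau_dw$. This contradicts \eqref{eq:moves}.

The permutation $\alpha$ moves a fraction $p/2^{|\tau|}\leq1/(2m)$ of $\F_2^\rho$. So our family extends to $2m$ permutations with disjoint supports and the same cycle type as $\alpha$. Let $h_1=\alpha_\rho,h_2,\ldots,h_{2m}$ be the corresponding gates. They form a basis of an elementary abelian $p$-group $N$, and every permutation of this basis is induced by conjugation in $\Gamma_\rho$. The element $n=h_1h_2^{-1}$ normally generates $\Gamma$ by Lemma~\ref{l:normal}.

Let $\theta$ be a character with $\theta(n)\neq0$. It takes at least two values on the basis, so one of these values is taken at most $m$ times. After permuting the basis, we may assume that $\theta$ takes this value at $h_1$ and at none of the $m$ basis elements $gh_1g^{-1}$ with $g\in F$. Then $\theta$ excludes every element of $F$.
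\end{proof}

\begin{Cor}\label{c:ideals}
Let $\Gamma=\Gamma(\G)$ and let $K$ be a commutative ring with unit. The ideals of $K\Gamma$ are exactly the sets $\mathfrak a+\mathfrak b\,\omega(K\Gamma)$, where $\mathfrak a\subseteq\mathfrak b$ are ideals of $K$.
\end{Cor}
\begin{proof}
These sets are clearly ideals. Conversely, let $I$ be an ideal, let $c$ be a coefficient of an element of $I$, and let $g\in\Gamma$. Apply Theorems~\ref{t:criterion} and~\ref{t:gates} over $K[1/2]$ and over $K[1/3]$, and clear denominators. We find that $2^ic(g-1)$ and $3^ic(g-1)$ lie in $I$ for large $i$. Hence $c(g-1)\in I$.

Thus $\mathfrak b\,\omega(K\Gamma)\subseteq I\subseteq\mathfrak b\,K\Gamma$, where $\mathfrak b$ is generated by the coefficients of elements of $I$. Each element of $I$ is congruent to its augmentation modulo $\mathfrak b\,\omega(K\Gamma)$. So we may take $\mathfrak a$ to be the image of $I$ under the augmentation map.
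\end{proof}

\subsection{Finite generation}
On $\F_2^m$, a \emph{negation} adds $1$ to one coordinate, and a \emph{Toffoli map} adds the product of two coordinates to a third. For $m\geq4$, the negations, the transvections and the Toffoli maps generate the alternating group of $\F_2^m$~\cite{SPMH}.

\begin{Prop}\label{p:fg}
If $\G$ is Hausdorff and $\F_2\G$ is a finitely generated algebra, then $\Gamma(\G_4)$ is finitely generated.
\end{Prop}
\begin{proof}
The algebra $\F_2\G_4=M_4(\F_2\G)$ acts on locally constant functions on the unit space of $\G_4$ by $(af)(y)=\sum_{r(\gamma)=y}a(\gamma)f(d(\gamma))$. Under this action, $1+UV^\ast$ is the gate $t(U,V)$. By \eqref{eq:En}, the subgroup of $\Gamma(\G_4)$ generated by the gates of linear maps is therefore a quotient of $E_4(\F_2\G)$. The latter is finitely generated, by the relations $[1+ae_{ij},1+be_{jl}]=1+abe_{il}$.

Let $\tau=\{U_1,\ldots,U_4\}$ be the tower that identifies the first copy of $X$ with each of the four copies. Let $H$ be generated by the linear gates and the finite group $\Gamma(\G_4)_\tau$. We show that $H=\Gamma(\G_4)$.

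Let $W$ be a non-empty compact open subset of the base of $\tau$. The commutator of $t(U_1W,U_2W)$ with the negation of coordinate $2$ on $\tau$ is a negation on $\tau W$. Its commutator with the Toffoli gate on $\tau$ that adds the product of coordinates $3$ and $4$ to coordinate $2$ is a Toffoli gate on $\tau W$. Thus $H$ contains a negation and a Toffoli gate on each restriction of $\tau$.

Let $\sigma$ be any tower, and take $\rho=\sigma Z\sqcup\tau B$ as in Lemma~\ref{l:towers}(3). Permutations of coordinates are linear, so $H$ contains all negations, transvections and Toffoli gates on $\rho$. Hence it contains the gates of all even permutations of $\F_2^\rho$, and in particular all gates on $\sigma Z$. The result follows from (L3).
\end{proof}

\begin{proof}[Proof of Theorem C]
Every countable group embeds in an infinite finitely generated simple group $\Lambda$~\cite{Hall}. By~\cite{GJS}, the group $\Lambda$ acts freely on some non-empty closed invariant subset $X$ of $\{0,1\}^\Lambda$, which we may take to be minimal. The transformation groupoid $\G=\Lambda\ltimes X$ is Hausdorff and satisfies our standing assumptions. Its algebra over $\F_2$ is generated by $\Lambda$ and the characteristic function of one cylinder. So $\Gamma=\Gamma(\G_4)$ is finitely generated by Proposition~\ref{p:fg}, and its ideals are given by Corollary~\ref{c:ideals}.

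Since $\Lambda$ is perfect, Whitehead's lemma shows that $\operatorname{diag}(\lambda,1,1,1)\in E_4(\F_2\G)$ for each $\lambda\in\Lambda$. As in the proof of Proposition~\ref{p:fg}, these matrices act on locally constant functions as elements of $\Gamma$. They translate the restriction of a function to the first copy of $X$, so the action is faithful. Thus $\Lambda$ embeds in $\Gamma$.
\end{proof}

\end{document}
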